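\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\SAut}{\operatorname{SAut}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\F}{\operatorname{F}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tv}{\mathrm{tv}}
\newcommand{\tmix}{t_{\mathrm{mix}}}

\title[Sampling generating tuples of a finite group]{Sampling generating tuples of a finite group: the product replacement algorithm beyond the spectral gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a finite group with a generating $k$-tuple, $k\geq5$. We prove that the product replacement walk is close to its limiting distribution after $O(k\log k\log|G|)$ steps. The previous bound for general groups was $O(k^2\log|G|)$, which is all that the spectral gap can give. We also determine the mixing time up to a factor $O(\log^2k)$ for every group and every initial tuple. The proof rests on a strengthening of property (T). Once an unlikely set of paths is discarded, the average of the products of $O(k\log k)$ random Nielsen moves has exponentially small norm in every unitary representation of $\SAut(\F_k)$ without invariant vectors.
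\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finite group given by a generating $k$-tuple. The product replacement algorithm \cite{Celler} repeatedly picks two entries of the tuple and multiplies one of them by the other or by its inverse. This is a random walk on a graph $\Gamma'_k(G)$, whose vertices are the tuples reachable from the initial one. It is the usual source of randomness in computational group theory. How many steps does it need to become close to uniform? The question goes back to Diaconis and Saloff-Coste \cite{DS}, and its early history is told in \cite{Pak}.

Lubotzky and Pak \cite{LP} saw that property (T) for $\SAut(\F_k)$ would give an answer that is uniform in $G$. Property (T) was established in \cite{KNO,KKN}, with a spectral gap of order $1/k$. Since $\Gamma'_k(G)$ has at most $|G|^k$ vertices, the walk mixes in $O(k^2\log|G|)$ steps. Marcinkowski and Mizerka \cite{MM} obtained the same bound for a variant with an accumulator. They raised the possibility that the algorithm converges much faster. They also pointed out that the order $1/k$ is sharp, so that a better estimate of the gap cannot prove this.

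We show that the convergence is indeed much faster. Throughout, $c$ and $C$ denote positive absolute constants.

\begin{theorem*}[Corollary \ref{c:pra}]
Let $G$ be a nontrivial finite group with a generating $k$-tuple, $k\geq5$. Let $\mu_t$ be the distribution of the lazy product replacement walk after $t$ steps, and let $U$ be the uniform distribution on $\Gamma'_k(G)$. Then
$$
\|\mu_t-U\|_{\tv}\leq\epsilon\quad\text{for}\quad t\geq Ck\big(\log k\,\log|G|+\log(\epsilon^{-1})\big).
$$
Moreover, the mixing time satisfies
$$
\frac{c}{\log k}\,\log|\Gamma'_k(G)|\ \leq\ \tmix\ \leq\ C\log k\,\log|\Gamma'_k(G)|.
$$
\end{theorem*}

The lower bound only says that the walk must be able to reach most vertices. So, up to a factor $O(\log^2k)$, the walk mixes as soon as counting allows it to. Nothing is assumed about the structure of $G$ or about the size of $k$ relative to $|G|$. The initial tuple may be a minimal generating set, and we do not need to know which tuples are reachable from it.

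Bounds of this order were known for particular groups. For fixed $G$ and $k\to\infty$ the mixing time has order $k\log k$, see Peres, Tanaka and Zhai \cite{PTZ}. Ben-Hamou \cite{BH} proved the bound $O(k^2\log k)$ for $G=\Z_2^k$; see also \cite{BO} for $\Z_p^k$. Pillai and Smith \cite{PS} proved the bound $O(kd\log k)$ for $G=\Z_2^d$, conjectured by Ben-Hamou and Peres, and also treated Heisenberg groups. The arguments in \cite{BH,PS} use logarithmic Sobolev inequalities and an explicit description of the state space. Our theorem contains these bounds for $\Z_2^d$ and extends them to all finite groups.

We deduce it from a statement about $\SAut(\F_k)$ alone. Let $p$ be the distribution of one lazy step.

\begin{theorem*}[Theorem \ref{t:norm}]
For every $k\geq5$ there are $T_0\leq Ck\log k$ and probability measures $q,q'$ on $\SAut(\F_k)$ such that
$$
p^{*T_0}=(1-\tfrac1k)\,q+\tfrac1k\,q'\qquad\text{and}\qquad\|\pi(q)\|\leq e^{-ck}
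$$
for every unitary representation $\pi$ without nonzero invariant vectors.
\end{theorem*}

In contrast, $\|\pi(p^{*T_0})\|$ can be as large as $k^{-C}$, see Example \ref{e:sparse}. Thus the smallness of the spectral gap is caused by rare paths, and one set of rare paths accounts for it in all representations.

The proof goes as follows. We show that a vector which is not contracted exponentially by the walk must look like an invariant vector with few \emph{defects}. Under Nielsen moves the defects spread by a combinatorial rule that does not depend on the representation. Along a typical path no small set of defects can remain small. For this to work, the defects must be defined up to an error $e^{-ck}$. This is the purpose of Theorem \ref{t:angle}, which says that the fixed subspaces of two overlapping copies of $\SAut$ meet at an angle exponentially close to a right angle.

The only deep result we use is the estimate of Kazhdan constants from \cite{KNO,KKN}, whose proof is computer assisted. We need no new computer calculations. Our constants are large, and we do not know whether the product $\log k\log|G|$ can be replaced by $\log(k|G|)$, see Remark \ref{r:sharp}.

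Several ideas come from elsewhere. Lemma \ref{l:join} is a quantitative, finite rank form of the commuting limit projections of Sauer and Schesler \cite{SS}, whose work builds on Nitsche's \cite{Nit}. The two group identities in its proof correspond to their absorption and local commutator conditions. The underlying multiplication of double cosets is due to Neretin \cite{Ner}. The proof of Theorem \ref{t:angle} adapts Nachtergaele's martingale method \cite{Nach}; compare \cite{KL}. The histories in Section \ref{s:defects} resemble the stopping sets of coding theory \cite{Di}.

\textbf{Outline}. Section \ref{s:pra} fixes the notation. In Section \ref{s:angles} we estimate the angles between fixed subspaces. In Section \ref{s:defects} we define defects and describe how they spread. In Section \ref{s:walk} we reveal a part of the randomness of the walk and study what remains. The two theorems above are proved in Section \ref{s:main}.

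\section{Product replacement algorithm}\label{s:pra}

Let $\F_k=\la x_1,\ldots,x_k\ra$ be the free group. We call the indices $1,\ldots,k$ \emph{sites} and the elements $x_i^{\pm1}$ \emph{letters}. The site of a letter $\alpha$ is denoted by $|\alpha|$. If a word $w$ does not involve this site, then $E_{\alpha,w}$ is the automorphism that sends $\alpha$ to $\alpha w$ and fixes the other generators. We compose automorphisms as functions, so
\begin{equation}\label{eq:conj}
E_{\alpha,u}E_{\alpha,w}=E_{\alpha,uw},\qquad \phi E_{\alpha,w}\phi^{-1}=E_{\alpha,\phi(w)},
\end{equation}
whenever $\phi$ fixes $\alpha$ and preserves the subgroup generated by the other generators.

The \emph{Nielsen moves} are the automorphisms $E_{\alpha\beta}=E_{\alpha,\beta}$ with $|\alpha|\neq|\beta|$. They form a symmetric set $N_k$ of size $4k(k-1)$. It generates the group $\SAut(\F_k)$ of automorphisms that have determinant $1$ on the abelianisation. Moves with disjoint sites commute, and so do $E_{\alpha\beta}$ and $E_{\alpha^{-1}\gamma}$. For letters at three different sites, \eqref{eq:conj} gives
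\begin{equation}\label{eq:comm}
E_{\alpha\beta}E_{\gamma\alpha}E_{\alpha\beta}^{-1}=E_{\gamma\alpha}E_{\gamma\beta}.
\end{equation}

Let $p$ be the probability measure that gives mass $\frac12$ to the identity and is otherwise uniform on $N_k$. If $\SAut(\F_k)$ acts transitively on a finite set $\Omega$, then $p$ defines a lazy random walk on $\Omega$. Given a starting point, $\mu_t$ is its distribution at time $t$, $U$ is the uniform distribution, and $\tmix$ is the least $t$ with $\|\mu_t-U\|_{\tv}\leq\frac14$.

Generating $k$-tuples of $G$ are the same as epimorphisms $e\colon\F_k\to G$, and $\SAut(\F_k)$ acts on them by $\psi.e=e\circ\psi^{-1}$. We write $\Gamma'_k(G)$ for the orbit of the initial tuple. The \emph{product replacement walk} is the lazy walk on this orbit.

We use the following result for $n=5$ from \cite{KNO}, and for $n\geq6$ from \cite[Section 5]{KKN}.

\begin{theorem}\label{t:kkn}
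There is $\kappa>0$ such that for all $n\geq5$, every unitary representation $\pi$ of $\SAut(\F_n)$ without nonzero invariant vectors, and every vector $v$,
$$
\max_{s\in N_n}\|\pi(s)v-v\|\geq\kappa n^{-1/2}\|v\|.
$$
\end{theorem}

\begin{example}\label{e:sparse}
Let $\SAut(\F_k)$ act on the nonzero elements of the abelianisation $\Z^k$, and let $\pi$ be the representation on $\ell^2(\Z^k\setminus\{0\})$. The move $E_{\alpha\beta}$ fixes $v$ if $v_{|\alpha|}=0$. Taking for $v$ a standard basis vector, we get $\|\pi(p^{*t})\|\geq(1-\frac1{2k})^t$. However, $v$ stays sparse for a long time only along very unusual paths. The support of $v$ is the model for a set of defects.
\end{example}

\section{Angles between fixed subspaces}\label{s:angles}

Fix a unitary representation of $\SAut(\F_k)$ and omit it from the notation. No constant below depends on it. For a subgroup $\Lambda$, let $P_\Lambda$ be the orthogonal projection onto the $\Lambda$-fixed vectors.

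For a set of sites $A$, let $H_A\cong\SAut(\F_{|A|})$ be generated by the Nielsen moves with both sites in $A$, and put $P_A=P_{H_A}$. The projections $P_A$ and $P_{A'}$ commute if $A$ and $A'$ are disjoint or nested. The group $H_A$ contains all signed permutations of determinant $1$ of the generators indexed by $A$.

For a set $J$ of at least five sites put
$$
\delta(J)=\max_{j\neq j'\in J}\|P_{J\setminus j}P_{J\setminus j'}-P_J\|.
$$

\begin{lemma}\label{l:weak}
We have $\delta(J)\leq(2+16\kappa^{-2})/|J|$.
\end{lemma}

\begin{proof}
Let $n=|J|$. Take unit vectors $u,v\in\ker P_J$ fixed by $H_{J\setminus j}$ and $H_{J\setminus j'}$ respectively. We have to bound $|\la u,v\ra|$. For $i\in J$ put $u_i=\sigma u$, where $\sigma$ is any even permutation of $J$ with $\sigma(j)=i$. This vector does not depend on $\sigma$ and is fixed by $H_{J\setminus i}$. Define $v_i$ in the same way, using $j'$. Let $\bar u$ and $\bar v$ be the averages of these vectors.

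The alternating group is $2$-transitive, so $\la u_i,v_{i'}\ra=\la u,v\ra$ for $i\neq i'$. Hence $|\la u,v\ra-\la\bar u,\bar v\ra|\leq2/n$. A Nielsen move in $H_J$ fixes all but two of the $u_i$, so it moves $\bar u$ by at most $4/n$. Theorem \ref{t:kkn} gives $\|\bar u\|\leq4\kappa^{-1}n^{-1/2}$, and the same holds for $\bar v$.
\end{proof}

\subsection{Almost commuting projections}

Each site $i$ carries three \emph{labels}: the \emph{read label} $i$ and the two \emph{write labels} $x_i$ and $x_i^{-1}$. For $j\in J$ and a label $\ell$ at a site outside $J$, we put
$$
g_{\ell,j}=\begin{cases}E_{x_jx_i}&\text{if $\ell$ is the read label $i$},\\ E_{\alpha x_j}&\text{if $\ell$ is the write label $\alpha$},\end{cases}
\qquad\qquad Z_\ell=P_J\,g_{\ell,j}\,P_J.
$$
Conjugating by signed permutations, we see that $Z_\ell$ does not depend on $j$. We also see that $\la H_J,g_{\ell,j}\ra$ contains all moves $E_{\gamma x_i^{\pm1}}$, respectively $E_{\alpha\gamma}$, with $|\gamma|\in J$.

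\begin{lemma}\label{l:join}
Let $\ell_1,\ldots,\ell_m$ be labels at sites outside $J$, not necessarily distinct. Let $\Lambda=\la H_J,g_{\ell_1,j},\ldots,g_{\ell_m,j}\ra$. Then
$$
\|Z_{\ell_m}\cdots Z_{\ell_1}-P_\Lambda\|\leq128\,m^2\delta(J).
$$
\end{lemma}

\begin{proof}
Write $P=P_J$ and $\delta=\delta(J)$. We may assume that $m\delta\leq\frac1{64}$, since otherwise the bound exceeds $2$. Both operators vanish on $\ker P$, so all vectors below are taken in the range of $P$. For $j\neq j'$ put
$$
Y_\ell=P-Z_\ell,\qquad W_{\ell\ell'}=P(1-g_{\ell,j})(1-g_{\ell',j'})P.
$$
The second operator does not depend on the pair $(j,j')$. We claim that
\begin{equation}\label{eq:W}
W_{\ell\ell}=Y_\ell,\qquad W_{\ell\ell'}=W_{\ell'\ell}.
\end{equation}

The first identity holds because
\begin{equation}\label{eq:absorb}
g_{\ell,j}\,g_{\ell,j'}=\phi\,g_{\ell,j}\,\phi^{-1}\quad\text{for some }\phi\in H_{\{j,j'\}}.
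\end{equation}
For a write label take $\phi=E_{x_jx_{j'}}$ and use \eqref{eq:conj}. For the read label $i$ take $\phi=E_{x_{j'}x_j^{-1}}$. Then both sides send $x_j$ to $x_jx_i$, fix $x_{j'}x_j^{-1}$, and fix the generators at all other sites.

For the second identity let $\ell\neq\ell'$, $g=g_{\ell,j}$ and $g'=g_{\ell',j'}$. These elements commute unless the labels are a read label and a write label of the same site. So let $\ell=i$ and $\ell'=x_i^{\pm1}$. By \eqref{eq:conj}, $g'gg'^{-1}$ equals $g\phi$ or $\phi^{-1}g$, where $\phi=E_{x_jx_{j'}}\in H_J$ commutes with $g'$. Hence $Pg'gP=Pgg'P$, and \eqref{eq:W} is proved.

Since $g_{\ell,j}$ commutes with $P_{J\setminus j}$, we have
\begin{equation}\label{eq:mult}
W_{\ell\ell'}-Y_\ell Y_{\ell'}=P(1-g_{\ell,j})\,(P_{J\setminus j}P_{J\setminus j'}-P)\,(1-g_{\ell',j'})P.
\end{equation}
Write $Y_\ell=S+\sqrt{-1}\,S'$ with $S,S'$ self-adjoint. Then $\|(1-g_{\ell,j}^{\pm1})f\|^2=2\la Sf,f\ra$. By \eqref{eq:W} and \eqref{eq:mult},
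$$
|\la(Y_\ell-Y_\ell^2)f,f\ra|\leq2\delta\la Sf,f\ra.
$$
Taking real parts gives $S^2\geq S^2-S'^2\geq(1-2\delta)S$. As $S\geq0$, it follows that $S\geq\frac12$ on $(\ker S)^\perp$. Let $f_1$ be the component of $f$ in this subspace. The vectors in $\ker S$ are fixed by $g_{\ell,j}$, so
\begin{equation}\label{eq:relative}
\|(1-g_{\ell,j})f\|\leq2\|f_1\|\leq4\|Y_\ell f_1\|=4\|Y_\ell f\|.
\end{equation}
Now \eqref{eq:mult} gives $\|(W_{\ell\ell'}-Y_\ell Y_{\ell'})f\|\leq8\delta\|Y_{\ell'}f\|$.

Put $e(f)=\max_i\|Y_{\ell_i}f\|$. For $\ell,\ell'$ in our list, the last estimate and \eqref{eq:W} yield
$$
\|Y_\ell Z_\ell f\|\leq8\delta\,e(f),\qquad \|Y_\ell Z_{\ell'}f\|\leq\|Y_\ell f\|+16\delta\,e(f).
$$
For the second inequality we used $Y_\ell Z_{\ell'}=Z_{\ell'}Y_\ell+Y_{\ell'}Y_\ell-Y_\ell Y_{\ell'}$.

Apply the factors of $M=Z_{\ell_m}\cdots Z_{\ell_1}$ to $f$ one at a time. The value of $e$ never exceeds $(1+16\delta)^me(f)\leq2e(f)$. Just after the $i$-th factor, the image of the current vector under $Y_{\ell_i}$ has norm at most $16\delta e(f)$. Each later factor increases this norm by at most $32\delta e(f)$. Thus
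$$
e(Mf)\leq32m\delta\,e(f)\leq\tfrac12e(f).
$$
By telescoping, $\|Mf-f\|\leq m\,e(f)$. So $M^nf$ converges to a vector on which $e$ vanishes. By \eqref{eq:relative} this vector is fixed by $\Lambda$. It equals $P_\Lambda f$, because $P_\Lambda M=P_\Lambda$. Finally,
$$
\|Mf-P_\Lambda f\|\leq m\sum_{n\geq1}e(M^nf)\leq64m^2\delta\,e(f)\leq128m^2\delta\|f\|.\qedhere
$$
\end{proof}

\subsection{Exponential decay}

\begin{lemma}\label{l:eight}
There is an absolute constant $n_0\geq9$ with the following property. If $|J|\geq n_0$, $B\subset J$, $|B|=8$ and $i\notin J$, then
$$
\|P_{B\cup i}(P_J-P_{J\cup i})\|^2\leq\tfrac1{18}.
$$
\end{lemma}

\begin{proof}
Write $P=P_J$ and $\delta=\delta(J)$. Let $\ell$ be a label at $i$, and let $R_\ell$ be the projection onto the vectors fixed by $\la H_J,g_{\ell,j}\ra$. For $I\subset B$ let $g_I$ be the product of the $g_{\ell,j}$, $j\in I$, in increasing order. We examine $Pg_{I'}^{-1}g_IP$ for $I\neq I'$.

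If $\ell$ is a write label $\alpha$, then $g_{I'}^{-1}g_I=E_{\alpha,w}$, where some generator $x_j$ occurs exactly once in $w$. So $w=\phi(x_j)$ for some $\phi\in H_J$, where the determinant can be corrected by inverting a generator indexed by $J\setminus B$. Hence $Pg_{I'}^{-1}g_IP=Z_\ell$.

If $\ell$ is the read label, then the $g_{\ell,j}$ commute and $g_{I'}^{-1}g_I=g_{I'\setminus I}^{-1}\,g_{I\setminus I'}$. By repeated use of \eqref{eq:absorb}, this element is conjugate under $H_J$ to $g_{\ell,j}^{\pm1}$ or to $g_{\ell,j'}^{-1}g_{\ell,j}$ with $j\neq j'$. So $Pg_{I'}^{-1}g_IP$ equals $Z_\ell$ or $Z_\ell^*$, or, as in \eqref{eq:mult}, is within $\delta$ of $Z_\ell^*Z_\ell$.

Let $f$ be a unit vector in the range of $P-R_\ell$. Then $\|Z_\ell f\|\leq128\delta$ by Lemma \ref{l:join}, so $|\la g_If,g_{I'}f\ra|\leq129\delta$ in all cases. Since $g_I\in H_{B\cup i}$, we get
$$
\|P_{B\cup i}f\|^2\leq\Big\|2^{-8}\sum_{I\subset B}g_If\Big\|^2\leq2^{-8}+129\delta.
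$$

Let $R_1,R_2,R_3$ be the projections of the three labels at $i$. By Lemma \ref{l:join},
$$
P-P_{J\cup i}=P-R_1R_2R_3+O(\delta)=(P-R_3)+(P-R_2)R_3+(P-R_1)R_2R_3+O(\delta).
$$
Thus $\|P_{B\cup i}(P-P_{J\cup i})\|\leq3(2^{-8}+129\delta)^{1/2}+O(\delta)$. As $\frac9{256}<\frac1{18}$, Lemma \ref{l:weak} finishes the proof.
\end{proof}

\begin{theorem}\label{t:angle}
For all sets of sites $A$ and $A'$,
$$
\|P_AP_{A'}-P_{A\cup A'}\|\leq2^{-(|A\cap A'|-n_0)/16}.
$$
\end{theorem}

\begin{proof}
The left side is $\|(P_A-P_{A\cup A'})P_{A'}\|\leq1$, so we may assume that $n=|A\cap A'|>n_0$. Number the sites so that $A=\{1,\ldots,m\}$ and $A'=\{m-n+1,\ldots,N\}$. Put $P^{(i)}=P_{\{1,\ldots,i\}}$ and $F_i=P^{(i)}-P^{(i+1)}$. The $F_i$ are mutually orthogonal projections. Let $v$ be a unit vector fixed by $H_{A'}$, and let $\tau_i=\sum_{i\leq h<N}\|F_hv\|^2$.

Let $m-n+n_0\leq i<N$. The projection $R=P_{\{i-7,\ldots,i+1\}}$ fixes $v$ and commutes with $P^{(i-8)}-P^{(i+1)}=F_{i-8}+\cdots+F_i$. Therefore
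$$
F_iv=F_iR\,(F_{i-8}+\cdots+F_i)v.
$$
By Lemma \ref{l:eight}, $\|F_iv\|^2\leq\frac1{18}\sum_{h=i-8}^i\|F_hv\|^2$. Summing, we get $\tau_i\leq\frac12\tau_{i-8}$ for $m-n+n_0\leq i\leq N$. Hence $\|(P_A-P_{A\cup A'})v\|^2=\tau_m\leq2^{-(n-n_0)/8}$.
\end{proof}

\section{Defects}\label{s:defects}

In this section and the next, $k$ is larger than a suitable absolute constant. Fix $0<\theta\leq\frac1{768}$ with $(3e/\theta)^\theta\leq2^{1/400}$. A set of labels is \emph{small} if it has at most $\theta k$ elements. The number $\nu$ of small sets is at most $2^{k/400}$. Put $\zeta=2^{-k/40}$, so that
$$
\nu^4\zeta\leq2^{-3k/200}.
$$

\subsection{Decomposition according to defects}

For a small set $D$ let
$$
\Lambda_D=\la E_{\alpha\beta}\colon\ \alpha\notin D,\ |\beta|\notin D\ra,\qquad Q_D=P_{\Lambda_D}.
$$
We think of the range of $Q_D$ as the vectors whose defects are contained in $D$. Note that $\Lambda_\emptyset=\SAut(\F_k)$.

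Let $J$ be a set of at least $k/2$ sites that carry no label of $D$. By \eqref{eq:comm}, $\Lambda_D$ is generated by $H_J$ and the elements $g_{\ell,j}$, where $\ell\notin D$ runs over the labels at sites outside $J$. By Theorem \ref{t:angle} we have $\delta(J)=O(2^{-k/32})$. So the error in Lemma \ref{l:join} is at most $\zeta$ for lists of length at most $6k$. In particular $Q_D$ is within $\zeta$ of the product of the corresponding $Z_\ell$, the empty product being $P_J$. By concatenating lists we obtain
\begin{equation}\label{eq:Q}
Q_{D'}Q_D=Q_{D'\cap D}+O(\zeta),\qquad Z_\ell Q_D=Q_{D\setminus\ell}+O(\zeta).
\end{equation}
In the first formula $D'$ is any small set, and $J$ is chosen to avoid both sets. The second formula also holds with $Z_\ell^*$ in place of $Z_\ell$, since $Z_\ell$ is within $\zeta$ of an orthogonal projection.

We isolate the exact set of defects by inclusion and exclusion. For a small set $D$ and a family $\mathcal R$ of small sets, put
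$$
\Theta_D=\sum_{D'\subset D}(-1)^{|D\setminus D'|}Q_{D'},\qquad\Pi_{\mathcal R}=\sum_{D\in\mathcal R}\Theta_D.
$$
Let $\Pi$ be the sum of $\Theta_D$ over all small sets. These operators are self-adjoint, and $u\Theta_D=\Theta_Du=\Theta_D$ for $u\in\Lambda_D$.

\begin{lemma}\label{l:theta}
The following estimates hold.
\begin{enumerate}
\item $\Theta_D^2=\Theta_D+O(\nu^2\zeta)$, and $\Theta_{D'}\Theta_D=O(\nu^2\zeta)$ for $D'\neq D$.
\item $\Pi_{\mathcal R}$ and $1-\Pi_{\mathcal R}$ have norm at most $1+O(\nu^4\zeta)$.
\item If $A$ misses at most $\theta k/3$ sites, then $\|(1-\Pi)P_A\|\leq2^{-k/100}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:Q}, up to $O(\nu\zeta)$ the operator $Q_{D''}\Theta_D$ equals $\Theta_D$ if $D\subset D''$. Otherwise it equals $0$, since the terms cancel in pairs. Summing with signs over $D''\subset D'$ gives (1). Hence $\Pi_{\mathcal R}^2=\Pi_{\mathcal R}+O(\nu^4\zeta)$, which gives (2). In (3), the set $D$ of all labels at sites outside $A$ is small, and $P_A=Q_D=\sum_{D'\subset D}\Theta_{D'}$. So $(1-\Pi)P_A=O(\nu^4\zeta)$ by (1).
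\end{proof}

\subsection{Propagation of defects}

For each of the two types of labels, a move $s=E_{\alpha\beta}$ has a \emph{source}, which is a label, and a \emph{target}, which is a site:
$$
\text{read type: source }|\alpha|\text{ is replaced by }|\beta|
$$
would be ambiguous in words, so we list them in a table.
\begin{center}
\begin{tabular}{l|cc}
type & source & target\\ \hline
read & $|\beta|$ & $|\alpha|$\\
write & $\alpha$ & $|\beta|$
\end{tabular}
\end{center}
Let $D,D'$ be sets of labels of one type. We say that $s$ \emph{links} $D$ and $D'$ if one of the following holds.
\begin{itemize}
\item The source is not in $D$, and $D'=D$.
\item The source is in both sets, they agree away from the target, and at least one of them has a label at the target.
\end{itemize}
The identity links each set only to itself. Linking is symmetric, and it never joins the empty set to a nonempty one.

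Now let $D,D'$ be arbitrary small sets. We call $(D,s,D')$ \emph{admissible} if $s$ links the read parts of $D$ and $D'$ and, in case these are empty, also their write parts. We call $(D,1,D')$ admissible if $D=D'$.

\begin{lemma}\label{l:rule}
Let $s\in N_k\cup\{1\}$. If $(D,s,D')$ is not admissible, then $\Theta_{D'}s\Theta_D=O(\nu^2\zeta)$.
\end{lemma}

\begin{proof}
For $s=1$ this is Lemma \ref{l:theta}. Let $s=E_{\alpha\beta}$. Let $J$ consist of the sites other than $|\alpha|,|\beta|$ that carry no label of $D\cup D'$. Fix $j\in J$ and put $\gamma=x_j$. Call a label $\ell\in D$ \emph{cleared} if
$$
usv=s\,g_{\ell,j}^{\pm1}\quad\text{for some }u\in\Lambda_{D'},\ v\in\Lambda_D.
$$
In that case $\Theta_{D'}s\Theta_D=\Theta_{D'}s\,g_{\ell,j}^{\pm1}\Theta_D$. Since $s$ commutes with $P_J$, we may replace $g_{\ell,j}^{\pm1}$ here by $Z_\ell$ or $Z_\ell^*$. By \eqref{eq:Q} and cancellation in pairs, both $Z_\ell\Theta_D$ and $Z_\ell^*\Theta_D$ are $O(\nu\zeta)$, and the required bound holds.

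So assume that no label of $D$ is cleared. The move $s^{-1}$ has the same sources and targets as $s$. Taking adjoints, we may make the same assumption for the triple $(D',s^{-1},D)$.

If $\ell\in D\setminus D'$ and $g_{\ell,j}$ commutes with $s$, then $u=g_{\ell,j}$ clears $\ell$. Hence $D$ and $D'$ agree on the read labels other than $|\alpha|$, and on the write labels other than $\alpha,\beta,\beta^{-1}$.

Consider the read labels. By \eqref{eq:comm},
$$
E_{\gamma\alpha}E_{\gamma\beta}\,s=sE_{\gamma\alpha},\qquad E_{\gamma\alpha}^{-1}\,s\,E_{\gamma\alpha}=sE_{\gamma\beta}.
$$
Suppose that $|\beta|\notin D$. If $|\alpha|\in D\setminus D'$, the first identity clears $|\alpha|$. The case $|\alpha|\in D'\setminus D$ is symmetric, so the read parts are equal. Suppose that $|\beta|\in D$. If $|\alpha|\notin D\cup D'$, the second identity clears $|\beta|$. Thus $s$ links the read parts.

Assume now that the read parts are empty. If $\alpha\notin D\cap D'$, then $s$ lies in $\Lambda_D$ or in $\Lambda_{D'}$, so $\Theta_{D'}s\Theta_D=\Theta_{D'}\Theta_D$. This is $O(\nu^2\zeta)$ unless $D=D'$, in which case the triple is admissible. If $\alpha\in D\cap D'$, the two sets agree away from the site $|\beta|$. Moreover $\beta\in D\cup D'$, since otherwise the identity $E_{\beta\gamma}\,s\,E_{\beta\gamma}^{-1}=sE_{\alpha\gamma}$ would clear $\alpha$. So the triple is again admissible.
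\end{proof}

Let $w_1,\ldots,w_T\in N_k\cup\{1\}$. A \emph{history} on $[u,v]\subset[0,T]$ is a sequence $D_u,\ldots,D_v$ of nonempty sets of labels of one type such that $w_t$ links $D_{t-1}$ and $D_t$ for $u<t\leq v$. Its \emph{width} $m_t$ at time $t$ is the number of sites carrying a label of $D_t$. Note that $|m_t-m_{t-1}|\leq1$. A history is \emph{narrow} if all its widths are at most $k/768$.

\begin{lemma}\label{l:path}
Let $T\leq k^2$ and suppose that there is no narrow history on $[0,T]$. If the representation has no nonzero invariant vectors, then
$$
\|\Pi w_T\Pi\cdots\Pi w_1\Pi\|\leq2^{-k/100}.
$$
\end{lemma}

\begin{proof}
Let $\mathcal R_0$ be the family of all small sets. Let $\mathcal R_t$ consist of the small sets $D'$ such that $(D,w_t,D')$ is admissible for some $D\in\mathcal R_{t-1}$. By Lemma \ref{l:rule},
$$
\Pi w_t\Pi_{\mathcal R_{t-1}}=\Pi_{\mathcal R_t}w_t\Pi_{\mathcal R_{t-1}}+O(\nu^4\zeta).
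$$
By Lemma \ref{l:theta}(2) all partial products have norm at most $2$. So our product equals $\Pi_{\mathcal R_T}w_T\cdots w_1\Pi_{\mathcal R_0}+O(T\nu^4\zeta)$.

Consider a chain $D_0,\ldots,D_T$ of small sets in which all triples are admissible. Its read parts are all empty, since otherwise they would form a narrow history. Then its write parts are all empty for the same reason. Hence $\mathcal R_T=\{\emptyset\}$ and $\Pi_{\mathcal R_T}=Q_\emptyset=0$.
\end{proof}

\section{Random walk in a partially revealed environment}\label{s:walk}

We want to condition on enough information to exclude narrow histories, while keeping enough randomness to contract vectors with many defects. The construction depends on constants $r\geq5$ and $0<\rho<1$, which are chosen in Lemma \ref{l:noise}.

Partition the sites into $n=\lfloor k/r\rfloor$ \emph{blocks} of sizes between $r$ and $2r$. The steps of the walk are generated independently, as follows. Choose $s_t\in N_k$ uniformly, and let $w_t$ be $s_t$ or $1$ according to a fair coin. The \emph{blocks of the step} are those containing the two sites of $s_t$. Independently, declare the step \emph{exposed} with probability $\rho$, and \emph{hidden} otherwise.

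For an exposed step, let $\omega_t=(s_t,w_t)$. For a hidden step, let $\omega_t$ be only the unordered pair of its blocks. We call $\omega=(\omega_t)$ the \emph{environment}. Given $\omega$, the $w_t$ are independent. Let $K_t$ be the conditional law of $w_t$, viewed as an element of the group ring.

\subsection{Contraction of vectors with many defects}

\begin{lemma}\label{l:noise}
One can choose absolute constants $r,\rho$ and an integer $L=O(k)$ so that, with probability at least $1-e^{-ck}$, the inequality
$$
\|(1-\Pi)K_L\cdots K_1\|\leq e^{-ck}
$$
holds in all unitary representations.
\end{lemma}

\begin{proof}
Put $\lambda=\theta/30$. Choose, in this order, an integer $d$, an integer $r\geq5$ and a number $\rho$ such that, with $\delta=2^{-(r-n_0)/16}$,
\begin{gather*}
4(1-\lambda^2/4)^d\leq\tfrac12;\\
2^d(2\delta)^\lambda\leq\tfrac12,\qquad 2^{d-r/100}\leq\tfrac12;\\
11\rho d\leq\lambda,\qquad (e/\rho)^{\rho d}\leq\sqrt2.
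\end{gather*}
Let $L=dn$.

\emph{Step 1: a typical environment.} Cut $\{1,\ldots,L\}$ into $O(1)$ intervals, called slices, of lengths between $\rho n/3$ and $\rho n$. A step is \emph{regular} if it is hidden, its two blocks are distinct, and no other step of its slice uses either of them. A step is irregular with probability at most
$$
\rho+\frac{2r}{k-1}+\rho n\cdot\frac{8r}k\leq9\rho+o(1).
$$
Changing one step changes the number of irregular steps by at most $5$. By the bounded differences inequality \cite{McD}, with probability at least $1-e^{-ck}$ there are at most $10\rho L$ irregular steps.

View the steps as the edges of a graph on the set of blocks. Given two disjoint families of at least $\lambda n$ blocks each, a step joins them with probability at least $\lambda^2/4$. So any two such families are joined, except with probability at most $4^n(1-\lambda^2/4)^{dn}\leq2^{-n}$.

Assume both properties. The second has the following consequence.
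\begin{itemize}
\item[$(*)$] After deleting any set of at most $4\lambda n$ blocks, the graph has a component with at least $(1-5\lambda)n$ blocks.
\end{itemize}
Indeed, if all components had fewer than $\lambda n$ blocks, some union of them would have between $\lambda n$ and $2\lambda n$ blocks. At least $\lambda n$ blocks would remain outside it, and no step would join the two families. So some component has at least $\lambda n$ blocks, and the others together have fewer than $\lambda n$.

\emph{Step 2: replacing steps by projections.} For a regular step $t$ with blocks $B,B'$, put $R_t=P_{B\cup B'}$. The operator $K_t$ is the lazy average of the moves with one site in each block. By \eqref{eq:comm} these moves generate $H_{B\cup B'}$, which has property (T) and rank at most $4r$. Hence
$$
K_tR_t=R_t,\qquad\|K_t(1-R_t)\|\leq1-\eta,
$$
where $\eta>0$ depends only on $r$.

Within a slice of length $h$, the projections $R_t$ commute with each other and with all the operators $K_{t'}$ of the slice. Split the space into their joint eigenspaces. On the sum of those where more than $\rho h$ of the $R_t$ vanish, the product over the slice has norm at most $(1-\eta)^{\rho h}$. We discard this part in each slice. What remains of each slice is still a contraction, so the total error is at most $e^{-ck}$.

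Up to this error, $K_L\cdots K_1$ is a sum of at most $(e/\rho)^{\rho L}\leq2^{n/2}$ products $X_L\cdots X_1$ of the following form. There are at most $11\rho L\leq\lambda n$ \emph{bad} steps, at which $X_t$ is $K_t$ or $K_t(1-R_t)$. All other steps are regular and have $X_t=R_t$. Each $X_t$ is a contraction, and it commutes with $P_A$ whenever $A$ is disjoint from the blocks of step $t$. It remains to show that
\begin{equation}\label{eq:goal}
\|(1-\Pi)X_L\cdots X_1\|\leq3\cdot2^{-n}.
\end{equation}

\emph{Step 3: merging clusters.} We expand $X_t\cdots X_1$ inductively into at most $2^t$ terms. Each term $Y$ comes with a partition of the blocks into \emph{clusters}, such that $P_AY=Y$ for every cluster $A$ with at least two blocks. Here a cluster is identified with its set of sites. We start with $Y=1$ and the partition into single blocks. To \emph{detach} a block means to remove it from its cluster and make it a cluster by itself.

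At a bad step we replace $Y$ by $X_tY$ and detach the blocks of the step. At any other step, let $A$ and $A'$ be the clusters containing its blocks $B$ and $B'$. We write
$$
R_tY=P_{A\cup A'}Y+(R_t-P_{A\cup A'})Y.
$$
In the first term we merge $A$ and $A'$. In the second, which we call an \emph{error}, we detach $B$ and $B'$. In all cases the property of the clusters is preserved, because projections of disjoint or nested sets commute.

An error has norm at most $2\delta\|Y\|$. Indeed, it vanishes if $A=A'$. Otherwise it equals
$$
(P_{B\cup B'}-P_{A\cup B'})Y+(P_{A\cup B'}-P_{A\cup A'})Y.
$$
The first summand vanishes if $A=B$. If $A\neq B$, then $Y=P_AY$, and Theorem \ref{t:angle} bounds it by $\delta\|Y\|$. The second summand is treated in the same way, using $A'$.

The final terms with more than $\lambda n$ errors therefore have total norm at most $2^{dn}(2\delta)^{\lambda n}\leq2^{-n}$. In any other final term $Y$, at most $4\lambda n$ blocks were ever detached. Two of the remaining blocks that are joined by a step lie in one cluster from that step on. By $(*)$, some cluster misses at most $5\lambda n$ blocks, hence at most $10\lambda k=\theta k/3$ sites. Lemma \ref{l:theta}(3) gives $\|(1-\Pi)Y\|\leq2^{-k/100}$. So these terms contribute at most $2^{dn-rn/100}\leq2^{-n}$. Since $\|1-\Pi\|\leq2$, we obtain \eqref{eq:goal}.
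\end{proof}

From now on $r$, $\rho$ and $L$ are fixed.

\subsection{Absence of narrow histories}

A \emph{potential history} is defined like a history, except that $D_{t-1}$ and $D_t$ may be linked by any element of the support of $K_t$. This notion depends only on $\omega$. Every history is a potential history.

\begin{lemma}\label{l:count}
There are absolute constants $a,z,\sigma\in(0,1)$ with the following property. Let $T\leq k^2$ and $\xi>0$, and consider the inequality
\begin{equation}\label{eq:count}
\frac ak\sum_{u\leq t<v}m_t\ \leq\ m_u\log\frac{3ek}{m_u}+m_v\log\frac1z+\xi.
\end{equation}
Each of the following holds with probability at least $1-k^6e^{-\xi}$, simultaneously for all $[u,v]\subset[0,T]$.
\begin{enumerate}
\item Every narrow history on $[u,v]$ satisfies \eqref{eq:count}.
\item Every potential history on $[u,v]$ with all widths at most $\sigma k$ satisfies \eqref{eq:count}.
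\end{enumerate}
\end{lemma}

\begin{proof}
Fix a nonempty set $D$ of labels of one type, occupying $m\leq k/2$ sites, and let $z\leq\frac16$. Give a set $D'$ that occupies $m'$ sites the weight $z^{m'-m}$. We estimate the expected total weight of the sets that can follow $D$.

Consider first the sets linked to $D$ by $w_t$. With probability at least $\frac12\cdot\frac m{2k}\cdot\frac12$ we have $w_t\neq1$, the source is in $D$, and the target is unoccupied. The total weight is then at most $3z\leq\frac12$. With probability at most $(m/k)^2$ both sites of $s_t$ are occupied, and the total weight is at most $4/z$. In all other cases it is $1$. So the expectation is at most
\begin{equation}\label{eq:exposed}
1-\frac m{16k}+\frac{4m^2}{zk^2}.
\end{equation}
For $z=\frac16$ and $m\leq k/768$, this is at most $1-\frac m{32k}$.

For potential histories, \eqref{eq:exposed} applies to the exposed steps. At a hidden step $D$ can be followed by itself and by at most $12r$ other sets. If neither block contains an occupied site, there are no other sets. If exactly one does, then all the other sets have weight $z$, because the target must lie in the other block. This case has probability at most $4rm/k$. The remaining case, including that of two equal blocks with an occupied site, has probability at most $(2rm/k)^2$. Averaging over exposed and hidden steps, the expectation is at most
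$$
1-\frac{\rho m}{16k}+48r^2z\,\frac mk+\frac{52r^3}z\cdot\frac{m^2}{k^2}.
$$
Put $a=\rho/32$. Choose $z\leq\frac16$ and then $\sigma\leq\frac12$ so small that this is at most $1-am/k$ for $m\leq\sigma k$.

Fix $u$ and $D_u$. By induction on $v$, the sum of
$$
z^{m_v-m_u}\exp\Big(\frac ak\sum_{u\leq t<v}m_t\Big)
$$
over the potential histories in (2) that start at $D_u$ has expectation at most $1$. There are at most $\binom km3^m\leq(3ek/m)^m$ choices of $D_u$ of a given type and width $m$. By Markov's inequality, the sum over all these choices is at most $e^\xi(3ek/m)^m$, except with probability $e^{-\xi}$. This implies \eqref{eq:count} for each term. A union bound over the type, $m$, $u$ and $v$ proves (2).

The same argument proves (1) with the constants $\frac1{32}$ and $\frac16$ in place of $a$ and $z$. Decreasing these constants only weakens \eqref{eq:count}.
\end{proof}

\begin{lemma}\label{l:nohistory}
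There is $T=O(k\log k)$ such that, with probability at least $1-k^{-2}$ over the environment,
$$
\mathbb P(\text{there is a narrow history on }[0,T]\mid\omega)\leq e^{-ck}.
$$
\end{lemma}

\begin{proof}
Let $T=6\lceil C_1k\log k\rceil$, with $C_1$ to be chosen. Apply Lemma \ref{l:count}(2) with $\xi=9\log k$, both to the sequence of steps and to its reversal. Both conclusions hold for a set of environments of probability at least $1-2k^{-3}$. Fix an environment in this set.

We claim that every potential history on $[T/3,2T/3]$ has some width greater than $\sigma k$. Suppose that one does not, and let $u$ be a time at which its width is minimal. Reversing time if necessary, we may assume that $u\leq T/2$. For $u\leq v\leq u+T/6$ put
$$
F(v)=\sum_{u\leq t<v}m_t\geq(v-u)m_u.
$$
If $v-u\geq22a^{-1}k\log k$, then
$$
m_u\log\frac{3ek}{m_u}+\xi\leq11m_u\log k\leq\frac a{2k}F(v).
$$
For such $v$, \eqref{eq:count} gives
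$$
F(v+1)=F(v)+m_v\geq\Big(1+\frac a{2k\log(1/z)}\Big)F(v).
$$
If $C_1$ is large enough, it follows that $F(u+T/6)>k^3$. This is impossible because $F\leq kT$, and the claim is proved.

Now suppose that there is a narrow history on $[0,T]$. We show that the conclusion of Lemma \ref{l:count}(1) fails for $\xi=a\sigma^2k/4$. Assume that it holds. Applied on $[0,T]$, it gives $\sum_tm_t=O(k^2)$. So there are times $u<T/3$ and $v>2T/3$ with $m_u,m_v=O(k/\log k)$. Applied on $[u,v]$, it gives
$$
\sum_{u\leq t<v}m_t\leq(\sigma^2/4+o(1))k^2.
$$
But by the claim the width exceeds $\sigma k$ between $u$ and $v$, and it changes by at most one at each step. Hence the sum is at least $(\sigma^2/2-o(1))k^2$, a contradiction.

That conclusion fails with probability at most $k^6e^{-\xi}$. By Markov's inequality, the conditional probability of failure given $\omega$ is at most $e^{-\xi/2}$, outside a set of environments of probability at most $k^6e^{-\xi/2}$.
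\end{proof}

\section{Proof of the main result}\label{s:main}

\subsection{Norm estimates}

\begin{theorem}\label{t:norm}
For every $k\geq5$ there are an integer $1\leq T_0\leq Ck\log k$ and probability measures $q,q'$ on $\SAut(\F_k)$ such that $p^{*T_0}=(1-\frac1k)q+\frac1kq'$, and $\|\pi(q)\|\leq e^{-ck}$ for every unitary representation $\pi$ without nonzero invariant vectors.
\end{theorem}

\begin{proof}
For bounded $k$ we take $T_0=1$ and $q=q'=p$, and use Theorem \ref{t:kkn}. So let $k$ be large. Let $T$ be given by Lemma \ref{l:nohistory}, put $T_0=L+T$, and index the steps by $-L<t\leq T$. Write $M_t=K_t\cdots K_{-L+1}$.

Call $\omega$ \emph{good} if it satisfies the conclusion of Lemma \ref{l:nohistory}, and also that of Lemma \ref{l:noise} for each of the $T+1$ intervals of $L$ consecutive steps. This condition does not depend on $\pi$, and it holds with probability at least $1-\frac1k$.

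Let $\omega$ be good. Then $\|(1-\Pi)M_t\|\leq e^{-ck}$ for $0\leq t\leq T$. Since $\|\Pi\|^{T+1}\leq2$, we can insert $\Pi$ at these times one by one, and obtain
$$
\|M_T-\Pi K_T\Pi\cdots\Pi K_1\Pi M_0\|\leq2(T+1)e^{-ck}.
$$
By conditional independence,
$$
\Pi K_T\Pi\cdots\Pi K_1\Pi=\mathbb E\big[\Pi w_T\Pi\cdots\Pi w_1\Pi\mid\omega\big].
$$
The operator under the expectation always has norm at most $2$. By Lemmas \ref{l:path} and \ref{l:nohistory}, its norm is at most $2^{-k/100}$ except with conditional probability $e^{-ck}$. Hence $\|M_T\|\leq e^{-ck}$, with a smaller $c$.

The measure $M_T$ is the conditional law of $w_T\cdots w_{-L+1}$ given $\omega$. Let $q$ be its average over the good environments. Then $\|\pi(q)\|\leq e^{-ck}$ and $p^{*T_0}\geq(1-\frac1k)q$. The difference defines $q'$.
\end{proof}

\subsection{Mixing time estimates}

\begin{theorem}\label{t:mixing}
Let $k\geq5$ and let $\SAut(\F_k)$ act transitively on a finite set $\Omega$. For every starting point and every $0<\epsilon<1$,
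$$
\|\mu_t-U\|_{\tv}\leq\epsilon\quad\text{for}\quad t\geq C\big(\log k\,\log|\Omega|+k\log(k/\epsilon)\big).
$$
\end{theorem}

\begin{proof}
Let $j=\lfloor t/T_0\rfloor$. The distance to $U$ does not increase with time, so it suffices to consider $jT_0$ steps. By Theorem \ref{t:norm}, $p^{*jT_0}$ is the expectation of a convolution of $j$ measures, each of which is independently $q'$ with probability $\frac1k$, and $q$ otherwise. The probability that at least $j/2$ of them are $q'$ is at most $2^jk^{-j/2}\leq k^{-j/16}$.

The space of functions on $\Omega$ with sum zero has no nonzero invariant vectors. So in all other cases the convolution has norm at most $e^{-ckj/2}$ on this space. Since $\|\mu_0-U\|_2\leq1$, the Cauchy--Schwarz inequality gives
$$
\|\mu_t-U\|_{\tv}\leq k^{-j/16}+\tfrac12|\Omega|^{1/2}e^{-ckj/2}.
$$
This is at most $\epsilon$ when
$$
j\geq\frac{16\log(2/\epsilon)}{\log k}+\frac{\log|\Omega|+2\log(1/\epsilon)}{ck}.
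$$
The theorem follows because $T_0\leq Ck\log k$.
\end{proof}

\begin{corollary}\label{c:pra}
Let $G$ be a nontrivial finite group with a generating $k$-tuple, $k\geq5$. The product replacement walk satisfies
$$
\|\mu_t-U\|_{\tv}\leq\epsilon\quad\text{for}\quad t\geq Ck\big(\log k\,\log|G|+\log(\epsilon^{-1})\big),
$$
and
$$
\frac c{\log k}\,\log|\Gamma'_k(G)|\leq\tmix\leq C\log k\,\log|\Gamma'_k(G)|.
$$
\end{corollary}

\begin{proof}
Some entry of the initial tuple is nontrivial, and we may multiply any subset of the other entries by it. Hence $2^{k-1}\leq|\Gamma'_k(G)|\leq|G|^k$, and both upper bounds follow from Theorem \ref{t:mixing}. The support of $\mu_t$ has at most $(4k^2)^t$ points. At time $\tmix$ it must contain three quarters of $\Gamma'_k(G)$, which gives the lower bound.
\end{proof}

\begin{example}
The Nielsen moves map onto the elementary matrices in $\SL_k(\Z)$. So Theorem \ref{t:mixing} applies to every finite transitive action of $\SL_k(\Z)$. For instance, the lazy walk by elementary matrices on $\SL_k(\Z_m)$ mixes in $O(k^2\log k\log m)$ steps, uniformly in $k\geq5$ and $m\geq2$. Its first $d$ columns mix in $O(kd\log k\log m)$ steps.
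\end{example}

\begin{remark}\label{r:sharp}
No general bound can be better than $k\log(k|G|)$. Let $G=\Z_m$ with $m$ prime, and start from $(1,0,\ldots,0)$. Lift the walk to $\Z^k$. The expected $\ell^1$-norm of the tuple at time $t$ is at most $(1+\frac1{2k})^t$. On the other hand, with probability at least $\frac12$, every lift of a uniform nonzero element of $\Z_m^k$ has norm at least $km/24$. By Markov's inequality, $\tmix\geq2k\log(km/100)$.

Thus the order $k\log k\log|G|$ is attained both when $|G|$ is bounded and when $k$ is bounded. When both grow, it exceeds the worst case by at most a factor $O(\min(\log k,\log|G|))$. We leave open whether this factor can be removed.
\end{remark}

\end{document}
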